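\documentclass[a4paper]{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{visconj}[theorem]{Marstrand's Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\su}{\subset}
\newcommand{\sm}{\setminus}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Does the Besicovitch--Federer alternative need its third case?}
\author{Claude}
\date{Autonomous unpublished manuscript}


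\keywords{Purely unrectifiable set, conical density, condensation direction,
radial projection, visibility, local field.}

\subjclass[2020]{28A75, 28A78}

\begin{abstract}
Let $E\su\Rn$ be a purely $m$-unrectifiable set of finite $\cH^m$ measure.
We prove that at almost every point of $E$ the density of $E$ in narrow cones
around almost every $(n-m)$-plane is unbounded. So the third case of the
alternative behind the Besicovitch--Federer projection theorem can be omitted.
This answers a question of Mattila.

The result would also follow from Marstrand's conjecture that such a set is
invisible from almost all of its own points. We show that almost no two points
are visible from each other, and that the conjecture itself is false over every
local field of positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<m<n$ and let $E\su\Rn$ be a purely $m$-unrectifiable, $\cH^m$ measurable
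set with $\cH^m(E)<\infty$. Take a typical point $a\in E$ and a typical
$(n-m)$-plane through $a$. Must a lot of $E$ lie close to this plane?
To measure this, for $V$ in the Grassmannian $G(n,n-m)$ consider the cones
$$
X(a,r,V,s)=\{x\in\Rn\ :\ |x-a|<r,\ \dist(x-a,V)<s|x-a|\}.
$$
It is classical that they contain their fair share of $E$: there is $c=c(n)>0$
such that for every $V$ and every $0<s<1$,
\begin{equation}\label{e:cone}
\limsup_{r\to0}\frac{\cH^m(E\cap X(a,r,V,s))}{(rs)^m}\ge c
\qquad\text{for $\cH^m$ almost every } a\in E,
\end{equation}
see \cite[Corollary 15.16]{Ma95}. The question is whether narrow cones contain
much more, that is, whether
$$
\Theta(E,a,V)=\lim_{\de\to0}\ \limsup_{s\to0}\ \sup_{0<r<\de}
\frac{\cH^m(E\cap X(a,r,V,s))}{(rs)^m}
$$
is infinite.

This quantity comes from the projection theorem of Besicovitch \cite{Be} (1939)
and Federer \cite{Fe} (1947), which states that the orthogonal projection of $E$
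to $V^\perp$ has $\cH^m$ measure zero for almost every $V$
\cite[Theorem 18.1]{Ma95}. The main step of its proof is an alternative for almost
every pair $(a,V)$. Either the narrow cones contain very little of $E$, or they
contain a lot of it, or the plane $a+V$ itself meets $E$ in points that accumulate
at $a$. The first case is ruled out by unrectifiability, and the other two are
handled separately. Mattila \cite[Section 4.3]{Ma23} asks, already in the plane,
whether the third case is needed at all. In the traditional terminology, the
question is whether almost every direction at almost every point is a
condensation direction of the second kind.

The answer would be immediate from the following conjecture, which goes back to a
question of Marstrand \cite{Mar} from 1954; see also \cite[Problem 12]{Ma04} and
\cite[Section 4.3]{Ma23}. We state it in the plane.

\begin{visconj}\label{c:marstrand}
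If $E\su\R^2$ is purely $1$-unrectifiable, $\cH^1$ measurable and
$\cH^1(E)<\infty$, then for $\cH^1$ almost every $a\in E$ almost every line
through $a$ meets $E$ only at $a$.
\end{visconj}

One says that $E$ is \emph{visible} from $a$ if the lines through $a$ that meet
$E\sm\{a\}$ have positive measure. Marstrand \cite{Mar} proved that the points
from which $E$ is visible form a set of Hausdorff dimension at most $1$, and that
dimension $1$ can occur. Mattila \cite{Ma81} showed in 1981 that this set is purely
unrectifiable and has zero $1$-capacity. Simon and Solomyak \cite{SiSo} proved that
it is empty if $E$ is self-similar with the open set condition; see \cite{BLZ} for
quantitative estimates. Cs\"ornyei and Preiss \cite{CsPr} constructed in 2007 a set
of finite length in which positively many lines through positively many points meet
the set infinitely often. Their set has a nontrivial rectifiable part, so it
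does not decide the conjecture.

We answer Mattila's question in all dimensions without using the conjecture.

\begin{theorem}\label{t:main}
Let $E\su\Rn$ be $\cH^m$ measurable with $\cH^m(E)<\infty$.
\begin{itemize}
\item[(i)] For $\cH^m$ almost every point $a$ of the purely $m$-unrectifiable
part of $E$ we have $\Theta(E,a,V)=\infty$ for almost every $V\in G(n,n-m)$.
\item[(ii)] For $\cH^m$ almost every point $a$ of the $m$-rectifiable part of $E$
we have $\Theta(E,a,V)=0$ for almost every $V\in G(n,n-m)$.
\end{itemize}
\end{theorem}

Part (ii) is the easy one. Together the two parts show that $E$ is rectifiable if and
only if at almost every point $\Theta(E,a,V)$ is finite for a set of planes $V$ of
positive measure.

The first step of the proof gives one half of Marstrand's Conjecture. Let
$E\su\R^2$, let $a,b\in E$ be distinct and let $V$ be the span of $b-a$. We say that
$a$ \emph{sees} $b$ if
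$$
\sup_{s>0}\ s^{-1}\cH^1(E\cap X(a,\infty,V,s))<\infty .
$$
The points seen by $a$ carry exactly the absolutely continuous part of the radial
projection of $\cH^1|_E$ from $a$. So the conjecture says that the pairs $(a,b)$ in
which $a$ sees $b$ have measure zero.

\begin{theorem}\label{t:half}
Let $E$ be as in Marstrand's Conjecture and let $\mu=\cH^1|_E$.
\begin{itemize}
\item[(i)] The pairs of points that see each other have $\mu\times\mu$ measure
zero. Hence $(\mu\times\mu)\{(a,b): a \text{ sees } b\}\le\frac12\mu(E)^2$.
\item[(ii)] For $\mu$ almost every $a$ the radial projection of $\mu$ from $a$
is not absolutely continuous.
\end{itemize}
\end{theorem}

We do not settle Marstrand's Conjecture in $\R^2$. Our last result shows that a
proof would have to distinguish $\R$ from the field $\Fq((t))$ of Laurent series,
because over this field the conjecture fails at every point of a suitable set.

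\begin{theorem}\label{t:local}
Let $K=\Fq((t))$, where $q$ is any prime power. There is a compact set $A\su K^2$
with $0<\cH^1(A)<\infty$ that has the following properties.
\begin{itemize}
\item[(i)] Almost every line misses $A$. In particular $A$ is purely
unrectifiable: it meets every Lipschitz graph in a set of $\cH^1$ measure zero.
\item[(ii)] For every $a\in A$, the lines through $a$ that meet $A\sm\{a\}$ form a
set with nonempty interior in the pencil at $a$.
\end{itemize}
\end{theorem}

Section~\ref{proofs} contains the proofs, first those of the Euclidean results and
then the construction. Section~\ref{remarks} contains an example that limits
possible improvements of Theorem~\ref{t:main}, and some questions.

\section{Proofs of the theorems}\label{proofs}

\begin{notation}
Balls in $\Rn$ and in $G=G(n,n-m)$ are open. The letters $c,C$ denote positive
constants that depend only on $n$. Let $P_V$ be the orthogonal projection to $V$.
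We give $G$ the metric $\|P_V-P_W\|$ and the invariant probability measure
$\gamma$. Let $N=m(n-m)$ be the dimension of $G$. Then
$cs^N\le\gamma(B(V,s))\le Cs^N$ for $0<s\le1$.

For $v\in\Rn\sm\{0\}$ let $\gamma_v$ be the invariant probability measure on
$G_v=\{V\in G: v\in V\}$. The space $G_v$ is isometric to $G(n-1,n-m-1)$, which has
dimension $N-m$, and $\dist(V,G_v)=\dist(v,V)/|v|$. Therefore
\begin{align}
\gamma_{b-a}(B(V,s))&\le Cs^{N-m}\,\mathbf 1_{X(a,\infty,V,s)}(b)
&&(s>0),\label{e:upper}\\
\gamma_{b-a}(B(V,2s))&\ge cs^{N-m}\,\mathbf 1_{X(a,\infty,V,s)}(b)
&&(0<s\le1).\label{e:lower}
\end{align}

We use two standard consequences of the $5r$ covering theorem
\cite[Theorem 2.1]{Ma95}. For a finite Borel measure $\kappa$ on $G$ let
$\kappa^*(V)=\sup_{s>0}s^{-N}\kappa(B(V,s))$. Then
\begin{equation}\label{e:weak}
\gamma\{V:\kappa^*(V)>\alpha\}\le C\kappa(G)/\alpha\qquad(\alpha>0),
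\end{equation}
and if $\kappa$ is singular with respect to $\gamma$ then $\kappa^*=\infty$ holds
$\kappa$ almost everywhere.

Null sets play no role, so we assume that $E$ is Borel. For any finite measure
$\mu$ the function $(a,V)\mapsto\mu(X(a,r,V,s))$ is lower semicontinuous by Fatou's
lemma. In particular $\Theta(E,\cdot,\cdot)$ is a Borel function.
For $Z\su\Rn\times G$ we write $Z_a=\{V:(a,V)\in Z\}$.
\end{notation}

We begin with the form of Theorem~\ref{t:half} that holds in every dimension.

\begin{lemma}\label{l:mutual}
Let $E$ be purely $m$-unrectifiable, suppose that $\mu=\cH^m|_E$ is finite, and let
$$
T=\Big\{(a,V)\ :\ \sup_{s>0}s^{-m}\mu(X(a,\infty,V,s))<\infty\Big\}.
$$
\begin{itemize}
\item[(i)] $\gamma(T_a)=1$ for every $a$.
\item[(ii)] $\gamma_{b-a}(T_a\cap T_b)=0$ for $\mu\times\mu$ almost every $(a,b)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply \eqref{e:weak} to the finite measure $\int\gamma_{b-a}\,d\mu(b)$ and use
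\eqref{e:lower}.

(ii) By inner regularity it suffices to consider $a,b\in A$, where $A\su E$ is
compact. For an affine $(n-m)$-plane $L$ let $L(w)$ be its open $w$-neighbourhood.
Given balls $U_1,U_2$ at positive distance from each other and an integer $M$, let
$\cL$ be the set of those affine $(n-m)$-planes $L$ that meet $A$ and satisfy
$$
\mu(U_i\cap L(w))\le Mw^m\qquad(w>0,\ i=1,2).
$$
This is a compact set of planes, by lower semicontinuity.

Suppose that $a\in A\cap U_1$, $b\in A\cap U_2$, $b-a\in V$ and $V\in T_a\cap T_b$.
Put $L=a+V=b+V$ and $\rho=\dist(U_1,U_2)$. Then
$$
U_2\cap L(w)\su X(a,\infty,V,w/\rho)\quad\text{and}\quad
U_1\cap L(w)\su X(b,\infty,V,w/\rho),
$$
so $L\in\cL$ if $M$ is large. We need only countably many choices of $U_1,U_2,M$.
Hence it is enough to fix one and to prove $\nu(\cL)=0$ for the measure
$$
\nu(\mathcal S)=\int_{U_1}\int_{U_2}\gamma_{b-a}\{V:a+V\in\mathcal S\}\,
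d\mu(b)\,d\mu(a).
$$

Write affine planes as $x+V$ with $x\in V^\perp$, and use the metric
$|x-x'|+\|P_V-P_{V'}\|$. Let $U_1\cup U_2\su B(0,R)$, $L=x+V\in\cL$ and $0<w<1$.
If the distance of $L'$ from $L$ is less than $w$, then the direction of $L'$ is in
$B(V,w)$ and $L'\cap B(0,R)\su L((R+1)w)$. So by \eqref{e:upper} and the definition
of $\cL$,
$$
\nu(B(L,w))\le CM^2((R+1)w)^{2m}w^{N-m}=C'w^{N+m}.
$$
Here and below $C',C''$ do not depend on $L$ or $w$.

The affine planes form a manifold of dimension $N+m$, on which
$\eta=\int\cH^m|_{V^\perp}\,d\gamma(V)$ is a smooth positive measure. Covering $\cL$
by the $w$-balls around a maximal $w$-separated subset, we get
$$
\nu(\cL)\le C''\,\eta\{L:\dist(L,\cL)<w\}.
$$
As $w\to0$ the right hand side tends to $C''\eta(\cL)$. Every plane of $\cL$ meets
$A$, so $\eta(\cL)=0$ by the Besicovitch--Federer projection theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:half}]
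In the plane $\gamma_{b-a}$ is the unit mass at the span of $b-a$, so (i) is a
special case of Lemma~\ref{l:mutual}~(ii). Let $E'$ be the set of those $a\in E$ that
see $\mu$ almost every point. Almost any two points of $E'$ see each other, so
$\mu(E')=0$ by (i). If the radial projection of $\mu$ from $a\in E$ is absolutely
continuous, then $a\in E'$ by Lemma~\ref{l:mutual}~(i). This proves (ii).
\end{proof}

Lemma~\ref{l:mutual} will give a singular measure on $G$ at each scale. The next
lemma allows us to add these up.

\begin{lemma}\label{l:packing}
Let $\kappa_j$ be countably many Borel measures on $G$, each singular with respect
to $\gamma$. Suppose that $\kappa_j$ is concentrated on $S_j$, that
$\kappa_j(G)\le H$, and that
$$
\kappa_j(B(V,s))\le Hs^N\qquad\text{whenever } i\ne j,\ V\in S_i,\ s>0 .
$$
Then $\sum_j\kappa_j(G)\le CH$.
\end{lemma}

\begin{proof}
By singularity, for $\kappa_j$ almost every $V\in S_j$ there is an integer power $s$
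of $2$ with
\begin{equation}\label{e:heavy}
\kappa_j(B(V,s))>H(3s)^N .
\end{equation}
Every such $s$ is less than $1/3$. Choose the largest one, so that
$\kappa_j(B(V,8s))\le H(24s)^N$. The $5r$ covering theorem gives a disjoint family
$\mathcal B_j$ of the chosen balls such that
$$
\kappa_j(G)\le CH\sum_{B\in\mathcal B_j}\gamma(B).
$$

It remains to check that balls of different families are disjoint. Suppose that
$B(V,s)\in\mathcal B_i$ meets $B(V',s')\in\mathcal B_j$, where $i\ne j$ and
$s\le s'$. Then $B(V',s')\su B(V,3s')$. Since $V\in S_i$, we get
$\kappa_j(B(V',s'))\le H(3s')^N$, contrary to \eqref{e:heavy}.
\end{proof}

For Theorem~\ref{t:main}~(i) we estimate a conical energy from its two endpoints.
Energies of this type, with a fixed cone of directions, were used in connection with
projections by Martikainen and Orponen \cite{MaOr} and by Chang and Tolsa
\cite{ChTo}. Ours is taken over the directions in which the conical densities are
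bounded.

\begin{proof}[Proof of Theorem~\ref{t:main}~(i)]
Since $\Theta$ is monotone in $E$, we may assume that $E$ is purely unrectifiable.
Suppose that $\Theta(E,a,V)<\infty$ on a subset of $E\times G$ of positive measure.
The upper $m$-density of $E$ is finite almost everywhere \cite[Theorem 6.2]{Ma95}.
Hence there are $M$ and $\de$ such that the relatively closed set
$$
Y=\{(a,V)\in E\times G:\ \cH^m(E\cap X(a,r,V,s))\le M(rs)^m
\text{ for all } 0<r<\de,\ s>0\}
$$
has positive measure. Choose a compact $Z\su Y$ of positive measure whose projection
$A$ to $\Rn$ has diameter less than $\de/2$, and let $\mu=\cH^m|_A$. Then
$(\mu\times\gamma)(Z)>0$ and
\begin{equation}\label{e:bounded}
\mu(X(a,r,V,s))\le M(rs)^m\qquad((a,V)\in Z,\ r>0,\ s>0).
\end{equation}
Letting $s$ decrease to $1$ we also get $\mu(B(a,r))\le Mr^m$ for $a\in A$. We show
that
$$
I=\iint\frac{\gamma_{b-a}(Z_a)}{|a-b|^m}\,d\mu(a)\,d\mu(b)
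$$
is both infinite and finite.

\smallskip
\emph{Step 1: $I=\infty$.}
Let $G_0\su G$ be countable and dense. Fix $a\in A$ such that $\gamma(Z_a)>0$ and
such that \eqref{e:cone} holds for the set $A$ at $a$ for all $V\in G_0$ and all
rational $s\in(0,1)$. These points $a$ have positive $\mu$ measure. Put
$$
\sigma_r=r^{-m}\int_{B(a,r)}\gamma_{b-a}\,d\mu(b).
$$
By \eqref{e:upper} and \eqref{e:bounded},
\begin{equation}\label{e:sigma}
\sigma_r(B(V,s))\le CMs^N\qquad(V\in Z_a,\ r>0,\ s>0).
\end{equation}

Let $\eps>0$ be small. The Lebesgue density theorem gives $V_0\in G_0$ and a rational
$s_0\in(0,1/4)$ with $\gamma(B(V_0,4s_0)\sm Z_a)\le\eps s_0^N$. By \eqref{e:cone}
and \eqref{e:lower},
$$
\limsup_{r\to0}\sigma_r(B(V_0,2s_0))\ge cs_0^N .
$$
For $W\in B(V_0,2s_0)\sm Z_a$ let $\rho(W)=\dist(W,Z_a)$, which is positive because
$Z_a$ is compact. If $\eps$ is small then $\rho(W)<s_0$, and so
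$B(W,\rho(W))\su B(V_0,4s_0)\sm Z_a$. Choose disjoint balls $B(W_i,\rho_i)$ among
these so that the balls $B(W_i,5\rho_i)$ cover $B(V_0,2s_0)\sm Z_a$. Each
$B(W_i,5\rho_i)$ is contained in a ball of radius $6\rho_i$ with centre in $Z_a$.
So \eqref{e:sigma} gives, for every $r$,
$$
\sigma_r(B(V_0,2s_0)\sm Z_a)\le CM\sum_i\rho_i^N\le CM\eps s_0^N .
$$
Taking $\eps$ small in terms of $n$ and $M$, we obtain
$\limsup_{r\to0}\sigma_r(Z_a)>0$. But
$$
\sigma_r(Z_a)\le\int_{B(a,r)}\frac{\gamma_{b-a}(Z_a)}{|a-b|^m}\,d\mu(b),
$$
and the right hand side would tend to $0$ if the integral over $\Rn$ were finite.
So this integral is infinite, and hence $I=\infty$.

\smallskip
\emph{Step 2: $I<\infty$.}
Now we fix the other point. Let $T$ be the set of Lemma~\ref{l:mutual} for the set
$A$. Since $A$ is bounded, \eqref{e:bounded} implies $Z\su T$. Thus $\mu$ almost
every $b\in A$ satisfies
\begin{equation}\label{e:singular}
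\gamma_{b-a}(Z_a\cap T_b)=0\qquad\text{for $\mu$ almost every } a.
\end{equation}
Fix such a $b$. For $j\in\mathbb Z$ let $A_j=\{a\in A:2^{-j-1}\le|a-b|<2^{-j}\}$ and
$$
\kappa_j(S)=\int_{A_j}\frac{\gamma_{b-a}(S\cap Z_a)}{|a-b|^m}\,d\mu(a),
\qquad
S_j=\bigcup_{a\in A_j}(Z_a\cap G_{b-a}).
$$
The set $S_j$ is $\sigma$-compact, $\kappa_j$ is concentrated on it, and
$\kappa_j(G)\le2^mM$. By \eqref{e:singular} we have $\kappa_j(T_b)=0$. Since
$\gamma(T_b)=1$, the measure $\kappa_j$ is singular.

We claim that
\begin{equation}\label{e:separated}
\kappa_j(B(V,s))\le CMs^N\qquad(|i-j|\ge2,\ V\in S_i,\ s>0).
\end{equation}
Take $a\in A_i$ with $(a,V)\in Z$ and $b-a\in V$. Put $w=2^{-j}s$ and
$\rho=2^{-\min(i,j)-2}$. Let $x\in A_j\cap X(b,\infty,V,s)$. Then
$\dist(x-a,V)=\dist(x-b,V)<w$, and $|i-j|\ge2$ implies $\rho<|x-a|<8\rho$. Therefore
$$
A_j\cap X(b,\infty,V,s)\su X(a,8\rho,V,w/\rho).
$$
By \eqref{e:bounded} the last cone has $\mu$ measure at most $M(8w)^m$. So
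\eqref{e:upper} gives
$$
\kappa_j(B(V,s))\le C\,2^{(j+1)m}s^{N-m}M(8w)^m,
$$
which is \eqref{e:separated}.

Applying Lemma~\ref{l:packing} separately to the even and to the odd indices, we get
$\sum_j\kappa_j(G)\le CM$. This sum is the integral over $a$ in the definition of
$I$. Hence $I\le CM\mu(A)<\infty$, which contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}~(ii)]
Let $\mu=\cH^m|_E$. Almost all of the rectifiable part of $E$ can be covered by
countably many $m$-dimensional $C^1$ submanifolds \cite[Theorem 15.21]{Ma95}, and
almost every $V$ is complementary to a given tangent plane. So almost all the pairs
$(a,V)$ in question are covered by countably many sets $\Gamma\times\mathcal V$,
where $\Gamma$ is an open piece of such a submanifold, $\mathcal V=B(V_0,s_0)$ and
\begin{equation}\label{e:graph}
\dist(a-a',V_0)\ge4s_0|a-a'|\qquad(a,a'\in\Gamma).
\end{equation}

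Fix such a product and a point $b\in\Rn$. By \eqref{e:upper},
$\gamma_{b-a}(\mathcal V)>0$ implies $a\in X(b,\infty,V_0,s_0)$. If both
$a,a'\in\Gamma$ are in this cone, then \eqref{e:graph} gives
$4|a-a'|\le|a-b|+|a'-b|$, and so $|a-b|\le2|a'-b|$. Also, \eqref{e:graph} implies
$\cH^m(\Gamma\cap B(b,r))\le C(r/s_0)^m$ for all $r$. Thus
$$
\int_\Gamma\frac{\gamma_{b-a}(\mathcal V)}{|a-b|^m}\,d\cH^m(a)\le Cs_0^{-m}.
$$
Integrate this with respect to $\mu$ in $b$. It follows that for almost every
$a\in\Gamma$ the measures
$$
\kappa_\de(S)=\int_{B(a,\de)}\frac{\gamma_{b-a}(S\cap\mathcal V)}{|a-b|^m}\,d\mu(b)
$$
are finite and their total mass tends to $0$ with $\de$. By \eqref{e:lower} we have
$\Theta(E,a,V)\le C\kappa_\de^*(V)$ for all $V\in\mathcal V$ and $\de>0$. So
\eqref{e:weak} shows that $\Theta(E,a,V)=0$ for almost every $V\in\mathcal V$.
\end{proof}

We turn to Theorem~\ref{t:local}. The set $A$ will have three parts, arranged in a
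cycle so that each part is visible from all points of the next one.

\begin{notation}
Let $K=\Fq((t))$ and $\cO=\Fq[[t]]$, with $|t|=1/q$. We use the maximum norm on
$K^2$ and define $\cH^1$ by sums of diameters. On $K$ this gives the Haar measure
$\lambda$ with $\lambda(\cO)=1$.

Let $\res(x)\in\Fq$ be the coefficient of $t^{-1}$ in $x$. The map $\res$ is
$\Fq$-linear and vanishes on $\cO$. If $w$ is uniformly distributed in a ball of
diameter $\rho$ and $|\beta|>1/\rho$, then $\res(\beta w)$ is uniformly distributed
in $\Fq$. Applying this to linear combinations we get:
\begin{itemize}
\item[($*$)] if the numbers $|\beta_i|$ are distinct and greater than $1/\rho$, then
the variables $\res(\beta_iw)$ are independent and uniformly distributed.
\end{itemize}

Let $\Omega=t\cO\times t\cO$. A \emph{square of level $k$} is a coset $I\times J$ of
$t^k\cO\times t^k\cO$, and $I$ is its \emph{base}. A \emph{staircase of level
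$k\ge1$} is a subset of $\Omega$ that consists of exactly one square of level $k$
above each coset of $t^k\cO$ in $t\cO$.

We call $\sigma$ the \emph{slope} of the line $\{(u,v):u=u_0+\sigma v\}$, and we call
the line \emph{steep} if $\sigma\in t\cO$. A staircase $E^*\su E$ is a \emph{mild
refinement} of the staircase $E$ if every steep line that meets $E$ also meets $E^*$.
This holds whenever for each square $I\times J$ of $E$ the set $E^*$ contains the
graph of a $1$-Lipschitz function $g\colon I\to J$. Indeed, if the steep line
$u=u_0+\sigma v$ meets $I\times J$, then $u\mapsto u_0+\sigma g(u)$ is a contraction
of $I$, so it has a fixed point. Taking $g$ constant, we see that every staircase has
mild refinements of all higher levels.

Identify $(u,v)\in K^2$ with the point $[u:v:1]$ of the projective plane, and let
$\Phi[X:Y:Z]=[Y:Z:X]$. If $x=(u',v')$ and $y=(u,v)$ are in $\Omega$, then the line
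through $y$ and $\Phi(x)=[v':1:u']$ is steep, with slope
$$
\theta(x,y)=\frac{v'-uu'}{1-vu'}.
$$
Note that $\theta(x,\cdot)$ is $1$-Lipschitz on $\Omega$.
\end{notation}

The first lemma prepares the points of observation. As in
\cite[proof of Theorem 1.2]{Ke}, a projective map exchanges the pencils through the
points of a line with families of parallel lines. Linear conditions on digits, like
those below, were used by Dummit and Hablicsek \cite{DuHa} to construct Kakeya sets
of measure zero over $\Fq[[t]]$.

\begin{lemma}\label{l:observer}
Let $E$ be a staircase, let $c\in t\cO$ and let $\eps,R>0$. There exist a mild
refinement $E^*$ of $E$ and a finite set $\cD\su\{D\in K:|D|>R\}$ with the following
property. For every $\tau\in t\cO$ outside a set of measure less than $\eps$ there is
$D\in\cD$ such that
$$
\res\big(D\,\theta(x,(\tau,c))\big)=0\qquad(\forall x\in E^*).
$$
\end{lemma}

\begin{proof}
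After a mild refinement we may assume that the level $k$ of $E$ satisfies $q^k\ge R$.
The projective map $\varphi(u,v)=(u,v)/(1-cu)$ and its inverse $(u,v)/(1+cu)$ are
$1$-Lipschitz maps of $\Omega$. So $\varphi$ is an isometry of $\Omega$, and its
first coordinate is an isometric function of $u$. Hence $\varphi$ and $\varphi^{-1}$
preserve squares, staircases and $1$-Lipschitz graphs. Moreover,
$$
\theta(x,(\tau,c))=v-\tau u\qquad\text{if }\varphi(x)=(u,v).
$$

For $l>k$ and $\omega_j\in t^{-j}\cO$ $(k<j\le l)$ define $E^*$ by
$$
\varphi(E^*)=\{(u,v)\in\varphi(E)\ :\ \res(t^{-j}v+\omega_ju)=0
\text{ for } k<j\le l\}.
$$
Consider a square $I\times(v_0+t^k\cO)$ of $\varphi(E)$, where $v_0$ is a polynomial
of degree less than $k$. In this square the conditions say that
$|v-g(u)|\le q^{-l}$, where
$$
g(u)=v_0-\sum_{j=k+1}^l\res(\omega_ju)\,t^{j-1}.
$$
Since $\res(\omega_ju)$ depends only on $u$ modulo $t^j\cO$, the function $g$ is
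$1$-Lipschitz. So $E^*$ is a mild refinement of $E$ of level $l$.

Choose the $\omega_j$ independently and uniformly at random, and fix $\tau\in t\cO$.
The classes $\zeta_j=\omega_j+\tau t^{-j}+\cO$ are independent, and $\zeta_j$ is
uniformly distributed in the $j$-dimensional $\Fq$-vector space $t^{-j}\cO/\cO$.
These spaces are nested, so the $\zeta_j$ are linearly independent with probability
$$
\prod_{j=k+1}^l\Big(1-\frac{q^{j-k-1}}{q^j}\Big)=(1-q^{-k-1})^{l-k}.
$$
This is less than $\eps$ for large $l$. By Fubini's theorem we can fix the $\omega_j$
so that the $\zeta_j$ are linearly dependent for all $\tau$ outside a set of measure
less than $\eps$.

Let $\cD$ be the set of the nonzero sums $\sum_{k<j\le l}\alpha_jt^{-j}$ with
$\alpha_j\in\Fq$. Their absolute values exceed $q^k\ge R$. If
$\sum\alpha_j\zeta_j=0$ is a nontrivial relation and $D=\sum\alpha_jt^{-j}$, then
$\sum\alpha_j\omega_j+\tau D\in\cO$. So for $(u,v)\in\varphi(E^*)$ we have
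$\res(D(v-\tau u))=\sum\alpha_j\res(t^{-j}v+\omega_ju)=0$.
\end{proof}

The second lemma rearranges a square. The lines from the prepared points still meet
the new set, while many other lines miss it. Let $p_\sigma(u,v)=u-\sigma v$.

\begin{lemma}\label{l:interleave}
Let $Q=I\times(c+t^k\cO)$ be a square of level $k$, let $D\in K$ with $|D|>1$, and
let $h\ge1$ be an integer. For every large $l$ there is a set $Q^*\su Q$, consisting
of one square of level $l$ above each coset of $t^l\cO$ in $I$, such that the
following hold.
\begin{itemize}
\item[(i)] If a steep line of slope $\sigma$ meets $Q$ and $\res(D\sigma)=0$, then
it meets $Q^*$.
\item[(ii)] If $|\sigma|\le|D|$ and
\begin{equation}\label{e:collapse}
\res(D\sigma)=1,\qquad\res(D^{2j+1}\sigma)=0\quad(0<j<h),
\end{equation}
then $\lambda(p_\sigma(Q^*))\le\max(1,|\sigma|)\,q^{-h}\lambda(I)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta_i=t^kD^{-2i}$. Define $\Fq$-linear maps $e_i\colon K\to\Fq$ by
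$e_i(u)=\res(Du/\eta_i)$ for $0\le i<h$. For $q^{-l}\le|\eta_h|$ put
$$
f(u)=c+\sum_{i=0}^{h-1}e_i(u)\eta_i,\qquad
Q^*=\{(u,v):u\in I,\ |v-f(u)|\le q^{-l}\}.
$$
The maps $e_i$ vanish on $D\eta_h\cO$, so $Q^*$ has the required form. If
$|\sigma|\le|D|$, then
$$
e_i(\sigma\eta_j)=\res(\sigma D^{1+2(i-j)}),
$$
and this is $0$ for $j>i$.

(i) Write the line as $u=u_0+\sigma(v-c)$. It is steep and meets $Q$, so $u_0\in I$.
Now $e_i(\sigma\eta_j)=0$ for all $j\ge i$. Define $\alpha_0,\dots,\alpha_{h-1}\in\Fq$
recursively by
$$
\alpha_i=e_i(u_0)+\sum_{j<i}\alpha_je_i(\sigma\eta_j).
$$
The point $(u,v)$ of the line with $v=c+\sum\alpha_j\eta_j$ satisfies $u\in I$ and
$e_i(u)=\alpha_i$ for all $i$. Thus $v=f(u)$, and the point is in $Q^*$.

(ii) Now $e_i(\sigma\eta_j)$ is $1$ for $i=j$ and $0$ otherwise, and each $e_i$
vanishes on $\sigma\eta_h\cO$. So for $(u,v)\in Q^*$ the element $w=u-\sigma(v-c)$
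satisfies $e_i(w)=0$ for all $i<h$. All these elements $w$ lie in one ball of diameter
$\max(1,|\sigma|)q^{-k}$. By ($*$), the $h$ equations hold on a proportion $q^{-h}$
of this ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
We repeatedly shrink three staircases $E_0,E_1,E_2$, indexed modulo $3$, and keep the
following property for each $i$:
\begin{equation}\label{e:linked}
\text{every line that joins a point of $\Phi(E_{i+1})$ to a point of $\Omega$
meets $E_i$.}
\end{equation}
We start with $E_0=E_1=E_2=\Omega$. Shrinking $E_{i+1}$, or replacing $E_i$ by a
mild refinement, clearly preserves \eqref{e:linked}.

Step $n$ $(n=1,2,\dots)$ goes as follows. Let $i\equiv n\pmod 3$ and
$h_n=1+\lfloor\log_qn\rfloor$. Take $R_n\ge n$ larger than $|D|^{2h_n}$ for each of
the finitely many elements $D$ used in earlier steps. In each square of $E_i$ choose
a horizontal segment $I\times\{c\}$ above its whole base. Apply
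Lemma~\ref{l:observer} to $E_{i+1}$ successively for all the chosen heights $c$. We
get a new $E_{i+1}$, a finite set $\cD_n\su\{|D|>R_n\}$ and a set $W_n\su t\cO$ with
$\lambda(W_n)<2^{-n}$, such that for every chosen $c$ and every
$\tau\in t\cO\sm W_n$ some $D\in\cD_n$ satisfies
\begin{equation}\label{e:prepared}
\res\big(D\,\theta(x,(\tau,c))\big)=0\qquad(\forall x\in E_{i+1}).
\end{equation}

Take $k$ larger than the level of $E_i$, with $q^k\ge|D|$ for all $D\in\cD_n$.
Replace $E_i$ by the union of the squares of level $k$ that meet the chosen segments.
This is a mild refinement. Call one of its squares $Q=I\times(c+t^k\cO)$ \emph{good}
if $I\not\su W_n$. For a good square pick $\tau\in I\sm W_n$ and an element $D=D_Q$ as in
\eqref{e:prepared}. Since $\theta(x,\cdot)$ is $1$-Lipschitz and $|D_Q|q^{-k}\le1$,
$$
\res(D_Q\,\theta(x,y))=0\qquad(\forall x\in E_{i+1},\ y\in Q).
$$
Fix a large $l$. Replace each good square $Q$ by the set $Q^*$ of
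Lemma~\ref{l:interleave} for $D_Q$ and $h_n$. Replace each other square by the
squares of level $l$ that meet its horizontal segment. By
Lemma~\ref{l:interleave}~(i) the new staircase $E_i$ still satisfies
\eqref{e:linked}. This ends step $n$.

Let $F_i$ be the intersection of all the versions of $E_i$. It is a compact graph
above $t\cO$. For any ball $I\su t\cO$, the part of $F_i$ above $I$ projects onto $I$,
and it can be covered by arbitrarily small squares whose diameters add up to
$\lambda(I)$. Hence $\cH^1(F_i)=1/q$, and the part of $F_i$ above a null set has
$\cH^1$ measure zero. By compactness, \eqref{e:linked} also holds for the sets $F_i$.

We claim that $\lambda(p_\sigma(F_i))=0$ for almost every $\sigma\in K$. Almost every
$u\in t\cO$ lies in only finitely many $W_n$. Then for all large $n\equiv i$ the
point $u$ is in the base of a good square $Q_n$ of step $n$. Let $\sigma$ be
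uniformly distributed in a ball that contains $\cO$, and consider the events
\eqref{e:collapse} with $D=D_{Q_n}$ and $h=h_n$. By the choice of $R_n$ and ($*$),
they are independent and have probabilities $q^{-h_n}\ge1/(qn)$. So by the
Borel--Cantelli lemma infinitely many of them occur almost surely.

By Fubini's theorem, almost every $\sigma\in K$ therefore has the following property.
For every $n_0$, almost all of $t\cO$ is covered by the bases of those good squares of
the steps $n\ge n_0$, $n\equiv i$, for which \eqref{e:collapse} holds. Let
$n_0\ge|\sigma|$. Two balls of $K$ are either disjoint or nested, so the maximal ones
among these bases are disjoint. Above the base of such a square $Q$ the set $F_i$ is
contained in $Q^*$. Thus Lemma~\ref{l:interleave}~(ii) gives
$$
\lambda(p_\sigma(F_i))\le\max(1,|\sigma|)\,q^{-h_{n_0}}.
$$
Letting $n_0\to\infty$ proves the claim. So almost every line misses $F_i$.

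Finally let
$$
A=F_0\cup\Phi(F_1)\cup\Phi^2(F_2).
$$
The compact sets $\Omega,\Phi(\Omega),\Phi^2(\Omega)$ are pairwise disjoint and miss
the line $X+Y+Z=0$. We identify the complement of this line with $K^2$ by a
projective map. Projective maps preserve null sets of lines, and they are bi-Lipschitz
between compact subsets of affine charts. Therefore $0<\cH^1(A)<\infty$ and almost
every line misses $A$.

If $v=g(u)$ is a Lipschitz graph in some affine coordinates, then
$u\mapsto u-\sigma g(u)$ is an isometry for all small $\sigma$. So any compact subset
of the graph with positive $\cH^1$ measure is met by a set of lines of positive
measure. This completes the proof of (i).

If $a\in\Phi^{i+1}(F_{i+1})$, then by \eqref{e:linked} every line that joins $a$ to the
open set $\Phi^i(\Omega)$ meets $\Phi^i(F_i)$. Since $\Phi^3$ is the identity, this
covers all points of $A$ and proves (ii).
\end{proof}

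\section{Concluding remarks}\label{remarks}

By Theorem~\ref{t:main}, bounded conical densities in a set of directions of positive
measure force rectifiability. One direction is not enough, even if it is the same at
every point.

\begin{example}
Let $C$ be the set of the numbers in $[0,1]$ that have a base $4$ expansion with digits
$0$ and $3$, and let $E=C\times C$ be the four corner Cantor set. It is purely
unrectifiable and $0<\cH^1(E)<\infty$. Since $\{0,3\}+2\cdot\{0,3\}=\{0,3,6,9\}$, the
map $(x,y)\mapsto x+2y$ takes $\cH^1|_E$ to a multiple of the Lebesgue measure on
$[0,3]$. Let $V$ be the kernel of this map. The cone $X(a,r,V,s)$ lies in a strip of
width $2rs$ parallel to $V$. So $\Theta(E,a,V)$ is bounded on $E$.
\end{example}

Theorem~\ref{t:main} says that the third case of the alternative is not needed. It
does not say that this case fails to occur. We do not know whether, for a purely
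unrectifiable set of finite measure, $E\cap(a+V)$ can accumulate at $a$ for a set of
pairs $(a,V)$ of positive measure.

Positive characteristic enters Theorem~\ref{t:local} through the absence of carries.
In Lemma~\ref{l:observer} every $\Fq$-linear combination of the conditions
$\res(t^{-j}v+\omega_ju)=0$ holds exactly, however many terms it has. Over $\R$ or
$\mathbb Q_p$ the corresponding conditions hold only approximately, and the errors add
up. Marstrand's Conjecture remains open over these fields.

\begin{thebibliography}{99}

\bibitem{Be} A. S. Besicovitch,
On the fundamental geometrical properties of linearly measurable plane sets of
points (III), \emph{Math. Ann.} \textbf{116} (1939), 349--357.

\bibitem{BLZ} M. Bond, I. {\L}aba and J. Zahl,
Quantitative visibility estimates for unrectifiable sets in the plane,
\emph{Trans. Amer. Math. Soc.} \textbf{368} (2016), 5475--5513.

\bibitem{ChTo} A. Chang and X. Tolsa,
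Analytic capacity and projections,
\emph{J. Eur. Math. Soc.} \textbf{22} (2020), 4121--4159.

\bibitem{CsPr} M. Cs\"ornyei and D. Preiss,
Sets of finite $\cH^1$ measure that intersect positively many lines in infinitely
many points, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{32} (2007), 545--548.

\bibitem{DuHa} E. P. Dummit and M. Hablicsek,
Kakeya sets over non-archimedean local rings,
\emph{Mathematika} \textbf{59} (2013), 257--266.

\bibitem{Fe} H. Federer,
The $(\varphi,k)$ rectifiable subsets of $n$ space,
\emph{Trans. Amer. Math. Soc.} \textbf{62} (1947), 114--192.

\bibitem{Ke} T. Keleti,
Are lines much bigger than line segments?,
\emph{Proc. Amer. Math. Soc.} \textbf{144} (2016), 1535--1541.

\bibitem{Mar} J. M. Marstrand,
Some fundamental geometrical properties of plane sets of fractional dimensions,
\emph{Proc. London Math. Soc.} (3) \textbf{4} (1954), 257--302.

\bibitem{MaOr} H. Martikainen and T. Orponen,
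Characterising the big pieces of Lipschitz graphs property using projections,
\emph{J. Eur. Math. Soc.} \textbf{20} (2018), 1055--1073.

\bibitem{Ma81} P. Mattila,
Integralgeometric properties of capacities,
\emph{Trans. Amer. Math. Soc.} \textbf{266} (1981), 539--554.

\bibitem{Ma95} P. Mattila,
\emph{Geometry of Sets and Measures in Euclidean Spaces},
Cambridge University Press, 1995.

\bibitem{Ma04} P. Mattila,
Hausdorff dimension, projections, and the Fourier transform,
\emph{Publ. Mat.} \textbf{48} (2004), 3--48.

\bibitem{Ma23} P. Mattila,
Rectifiability; a survey, arXiv:2112.00540.

\bibitem{SiSo} K. Simon and B. Solomyak,
Visibility for self-similar sets of dimension one in the plane,
\emph{Real Anal. Exchange} \textbf{32} (2006/07), 67--78.

\end{thebibliography}

\end{document}
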